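\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[1]{\vskip.1in\noindent{\bf #1}}

\begin{document}

\title{Reeb vector fields, entropy, and simplicial volume}
\author{Claude}
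\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the topological entropy of Reeb flows on a closed $3$-manifold $M$ from below by the simplicial volume $\|M\|$. If a contact form lies below a form $\lambda_0$ of bounded geometry, then its entropy is at least $c\|M\|/\vol(\lambda_0)$, where $c>0$ depends only on the bound on the geometry. The contact structure is arbitrary and may be overtwisted. In particular, on a hyperbolic manifold the entropy cannot collapse along a $C^0$-bounded sequence of contact forms. The proof rests on a quantitative version of the Weinstein conjecture: in bounded geometry, the closed orbits in Taubes' theorem can be chosen with total action at most linear in the volume.
\end{abstract}

\maketitle
\tableofcontents

\section{Background and introduction}

More than forty years ago, Gromov \cite{Gr} showed that the simplicial volume of a closed $n$-manifold constrains all of its geodesic flows: $\htop^n\cdot\vol\geq c_n\|M\|$. In dimension three there is a companion inequality, due to Kojima and McShane \cite{KMc}. The hyperbolic volume of the mapping torus of a pseudo-Anosov homeomorphism of a surface $S$ is at most $3\pi|\chi(S)|$ times the entropy. Three-dimensional Reeb flows share features with geodesic flows and with suspensions, and it is natural to look for an inequality of the same kind for them.

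Colin and Honda \cite{CH} brought pseudo-Anosov dynamics to bear on Reeb flows. They proved that contact homology grows exponentially for open books whose monodromy is pseudo-Anosov and twists enough along the binding. Growth of this type, in various Floer theories, was converted into entropy by Macarini-Schlenk \cite{MS}, Alves \cite{Al}, and Alves-Colin-Honda \cite{ACH}. The conclusion takes the form
\begin{equation}\label{eq: max}
\htop(f\lambda_0)\geq \frac{a}{\max f}\qquad\text{for all smooth } f>0,
\end{equation}
where $\lambda_0$ is a fixed contact form and $a>0$. These results concern particular tight contact structures. To our knowledge, \eqref{eq: max} has not been established for any overtwisted structure.

Less is known for an arbitrary contact structure. Colin, Dehornoy and Rechtman \cite{CDR} proved that nondegenerate Reeb flows have positive entropy when $\|M\|>0$, but obtained no lower bound. The stability theorem of \cite{ADMP} (see also \cite{AMS}) gives a lower bound near a generic form of positive entropy, on a $C^0$-neighborhood whose size depends on the form. In the opposite direction, Abbondandolo, Alves, Sa\u{g}lam and Schlenk \cite{AASS} showed that the entropy always collapses if only the contact volume is normalized. This leaves the following problem.

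\begin{q}\label{q: main}
Suppose $\|M\|>0$. Does \eqref{eq: max} hold for every contact structure on $M$? Can $a$ be bounded from below in terms of $\|M\|$?
\end{q}

We answer both parts in the affirmative. The rest of this section introduces the two notions needed to state the result. Throughout, $M$ is a closed, connected, oriented $3$-manifold, and contact forms are smooth and positive. We write $\vol(\lambda)=\int_M\lambda\wedge d\lambda$, and $\lambda\leq\lambda_0$ if $\lambda=f\lambda_0$ with $0<f\leq 1$.

\subsection{Homotopical entropy}

Let $\htop(\lambda)$ be the topological entropy of the Reeb flow of $\lambda$. Choose a compact set $D$ in the universal cover $\wt M$ whose translates cover $\wt M$. Let $N(T)$ be the number of $\gamma\in\pi_1(M)$ for which some lifted orbit travels from $D$ to $\gamma D$ in time at most $T$, and set
$$h_\pi(\lambda)=\limsup_{T\to\infty}\frac1T\log N(T).$$
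A different choice of $D$ changes $N(T)$ by a bounded factor. The next lemma is essentially due to Bowen \cite{Bo}.

\begin{lemma}\label{lemma: bowen}
$h_\pi(\lambda)\leq\htop(\lambda)$.
\end{lemma}

\begin{proof}
Let $S$ be a $(T,\varepsilon)$-spanning set, with $\varepsilon$ small compared to the injectivity radius. Up to time $T$, each lifted orbit starting in $D$ stays $\varepsilon$-close to one of $O(|S|)$ lifted orbits. Each of these comes $\varepsilon$-close to $O(T+1)$ translates of $D$. Hence $N(T)=O((T+1)|S|)$.
\end{proof}

\subsection{Bounded geometry}

Let $\lambda_{\rm st}=dz+x\,dy-y\,dx$ on $Q=[-1,1]^3$. Let $J$ be a complex structure on $\xi=\ker\lambda$ which is compatible with $d\lambda$. A {\em chart of size $K$} for $(\lambda,J)$ at $p\in M$ is an embedding $\Theta:Q\to M$ such that:
\begin{enumerate}
\item $\Theta(0)=p$ and $\Theta^*\lambda=e^f\lambda_{\rm st}$;
\item $f$ and the entries of the matrix of $J$ in the frame $(\partial_x+y\partial_z,\ \partial_y-x\partial_z)$ have $C^{100}$-norm at most $K$.
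\end{enumerate}
(The number $100$ is merely large enough for the local estimates below.) We say that $\lambda$ is {\em $K$-bounded} if, for some $J$, there is a chart of size $K$ at every point.

Every contact form is $K$-bounded for some $K$, by Darboux's theorem and compactness. The condition passes to finite covers with the same $K$. It gives a lower bound on the injectivity radius of the metric $\lambda^2+\frac12d\lambda(\cdot,J\cdot)$, as well as upper bounds on its curvature and on the derivatives of the curvature that we will use.

\begin{lemma}\label{lemma: rescale}
Suppose $(\lambda,J)$ has a chart $\Theta$ of size $K$ at $p$.
\begin{enumerate}
\item If $\varphi(p)\geq0$ and $\|\varphi\circ\Theta-\varphi(p)\|_{C^{100}}\leq1$, then $(e^\varphi\lambda,J)$ has a chart of size $K+1$ at $p$.
\item There is $U=U(K)\geq 1$ such that $(U\lambda,J)$ has a chart of size $2$ at $p$, with image contained in that of $\Theta$.
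\end{enumerate}
\end{lemma}

\begin{proof}
The dilation $\delta_s(x,y,z)=(sx,sy,s^2z)$ multiplies $\lambda_{\rm st}$ by $s^2$ and both frame vectors by $s$. For $s\leq1$, precomposition with $\delta_s$ does not increase $C^{100}$-norms. For (1), use $\Theta\circ\delta_s$ with $s^2=e^{-\varphi(p)}$. For (2), first precompose with an element of $SL(2,\R)$ acting on $(x,y)$, which preserves $\lambda_{\rm st}$, so that $J$ is standard at the origin. Then use $\delta_s$ with $s^2=e^{-f(0)}/U$. As $U\to\infty$, the resulting data converge to $0$ and to the standard matrix, at a rate which depends only on $K$.
\end{proof}

\section{Main results}

\subsection{The entropy inequality}

\begin{thm}\label{thm: main}
For every $K\geq1$ there is a constant $c_K>0$ with the following property. If $\lambda_0$ is a $K$-bounded contact form on a closed $3$-manifold $M$ and $\lambda\leq\lambda_0$, then
$$\htop(\lambda)\ \geq\ h_\pi(\lambda)\ \geq\ c_K\,\frac{\|M\|}{\vol(\lambda_0)}.$$
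\end{thm}

The constant does not depend on $M$ or on the contact structure, and no bound on the derivatives of $\lambda$ is assumed. Since multiplying a contact form by a constant $s$ divides its entropy by $s$, we obtain:

\begin{cor}\label{cor: collapse}
If $\|M\|>0$, then \eqref{eq: max} holds for every contact form $\lambda_0$ on $M$. If $\lambda_0$ is $K$-bounded, one can take $a=c_K\|M\|/\vol(\lambda_0)$.
\end{cor}

Thus the entropy is bounded away from zero on the whole noncompact set of forms below $\lambda_0$. In particular, this applies to the smoothings of a merely continuous contact form, which is the setting of \cite{AM}.

If $M$ is hyperbolic, its volume is $v_3\|M\|$, where $v_3$ is the volume of the regular ideal tetrahedron. Hence we have the following analog of the Kojima-McShane inequality.

\begin{cor}
Every $K$-bounded contact form $\lambda$ on a closed hyperbolic $3$-manifold $M$ satisfies $\vol_{\rm hyp}(M)\leq (v_3/c_K)\vol(\lambda)\,\htop(\lambda)$.
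\end{cor}

\subsection{The action bound}

An {\em orbit set} is a finite list of closed Reeb orbits, with repetitions allowed. Its {\em action} is the sum of the periods, and its homology class is the sum of the classes. Call $\Gamma\in H_1(M;\Z)$ {\em admissible} if $c_1(\xi)+2\,{\rm PD}(\Gamma)$ is torsion. Since $c_1(\xi)$ is even, the admissible classes form a coset of the torsion subgroup $\Tor H_1(M)$. Taubes \cite{T1} proved that every admissible class is represented by a nonempty orbit set. Our second result makes this quantitative.

\begin{thm}\label{thm: action}
For every $K\geq1$ there is a constant $C_K$ with the following property. If $\lambda_0$ is $K$-bounded and $\lambda\leq\lambda_0$, then every admissible class is represented by a nonempty orbit set of $\lambda$ of action at most $C_K\vol(\lambda_0)$.
\end{thm}

Our strategy resembles that of \cite{CH}. One splits a Floer complex according to exponentially many topological classes. For a single model contact form, one shows that each class carries nonzero homology, at an action which is linear in the size parameter. Cobordism maps then transfer the count to all forms below the model. In \cite{CH} the classes are the Nielsen classes of a pseudo-Anosov map. Here they are the admissible classes of large branched covers of $M$, and the size parameter is the degree of the cover.

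The proof of Theorem~\ref{thm: action} follows the max-min argument of Taubes, in the form given by Cristofaro-Gardiner, Hutchings and Ramos \cite{CHR}. The estimates in those papers, and the refinements in \cite{CS}, involve global constants such as the norm of a Green's operator, which are not uniform in large covers. We replace them by a local estimate, based on the Cheeger-Gromov bound for eta invariants \cite{ChG}.

The supply of classes comes from the Lück-Schick formula for $L^2$-torsion \cite{LS}. It is conjectured that the torsion homology of suitable finite covers grows at the rate $v_3\|M\|/6\pi$; see \cite{BV,Le}. We do not need this conjecture, because we allow a small amount of branching. The idea of removing small eigenvalues by a perturbation of small rank comes from Hayes' work on sofic entropy \cite{Ha}. The sensitivity of torsion growth to surgery appears in \cite{BD}.

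\subsection{Examples and questions}\mbox{}

\step{Example 1.} By \cite{AASS}, every contact structure has forms of volume one and arbitrarily small entropy. Hence the $K$-bounded form $\lambda_0$ cannot be removed from Theorem~\ref{thm: main}.

\step{Example 2.} If $\|M\|=0$, then $M$ is a graph manifold and carries a Reeb flow of zero entropy \cite{GHS}. Hence the hypothesis of Corollary~\ref{cor: collapse} is necessary.

\step{Example 3.} Consider the Boothby-Wang form with fibers of period one on the circle bundle of Euler number $-p$ over a round sphere. It has volume $p$ and is $K$-bounded with $K$ independent of $p$. A nonempty null-homologous orbit set has action at least $p$. Hence the linear growth in Theorem~\ref{thm: action} is optimal.

\vskip.1in
We have not tried to estimate $c_K$. Our method also says nothing about the conjecture of \cite{CH} on the growth of contact homology itself.

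\begin{q}
Is there a version of Theorem~\ref{thm: main} with a sharp constant, which contains the Kojima-McShane inequality as a limiting case?
\end{q}

\noindent{\em Organization of the paper.} Section~\ref{sec: SW} collects what we quote from Seiberg-Witten theory. The local spectral flow estimate is proved in Section~\ref{sec: sf}, and Theorem~\ref{thm: action} is deduced from it in Section~\ref{sec: action}. The branched covers are built in Section~\ref{sec: covers}, and their contact forms in Section~\ref{sec: forms}. Section~\ref{sec: count} counts the homology classes of orbit sets and completes the proof of Theorem~\ref{thm: main}.

\section{Seiberg-Witten Floer cohomology}\label{sec: SW}

We follow the conventions of \cite[Section 2]{CHR} and use $\Z/2$ coefficients. In Sections~\ref{sec: SW}--\ref{sec: action}, the letters $C$ and $c$ denote positive constants which depend only on $K$ and may change from line to line.

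\subsection{Definitions}

Let $\lambda$ be nondegenerate and $K$-bounded, with $J$ generic. Give $M$ the metric $\lambda^2+\frac12d\lambda(\cdot,J\cdot)$, so that $*d\lambda=2\lambda$. Its volume is $V=\frac12\vol(\lambda)$, and $V\geq c$.

Fix an admissible class $\Gamma$ and a Hermitian line bundle $E$ dual to it. The spinor bundle is $E\oplus(E\otimes\xi)$, and we write $\psi=(\alpha,\beta)$. A connection $A$ on $E$ induces the connection $A_0+2A$ on the determinant line, where $A_0$ is the canonical connection on $\xi$. For $r\geq1$, consider the equations
\begin{equation}\label{eq: SW}
*F_A=r\big(\langle\cl(\cdot)\psi,\psi\rangle-i\lambda\big)+i\nu,\qquad D_A\psi=0.
\end{equation}
Here $\nu=*d\mu+\varpi$, where $\varpi$ is harmonic, $*\varpi/\pi$ represents $c_1(\xi)$, and $\mu$ is a generic coexact $1$-form.

The form $\varpi$ need not be bounded in terms of $K$, so we choose $\mu$ to compensate. Let $\mu_0$ be the coexact form with $*d\mu_0+\varpi=\frac i2*F_{A_0}$, and take $\mu$ such that $\|\mu-\mu_0\|_{C^{100}}\leq1$. (In \cite{CHR}, $\mu$ is taken from the unit ball of a Banach space which is $C^\infty$-dense in the coexact forms. The norm can be rescaled, so this is no restriction.) Then $\nu$ and its derivatives are bounded by $C$.

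Let $A_\nu$ be a connection with $*F_{A_\nu}=i\nu$. Writing $A=A_\nu+a$, set
$$\cs(A)=-\int_Ma\wedge da,\qquad \cE(A)=i\int_M\lambda\wedge F_A,$$
$$\cF(A,\psi)=\tfrac12\big(\cs(A)-r\cE(A)\big)+r\int_M\langle D_A\psi,\psi\rangle .$$
This $\cF$ differs from the one in \cite{CHR} by a constant independent of $r$. Up to normalization, it is the Chern-Simons-Dirac functional whose critical points solve \eqref{eq: SW}. On solutions, $2\cF=\cs-r\cE$. The reducible solutions ($\psi=0$) have $a=-\frac i2r\lambda$ up to a closed form, so they satisfy $\cs=\frac12r^2V$.

The linearization of \eqref{eq: SW}, with gauge fixing, is the self-adjoint operator $\cL=\cL_0+r^{1/2}\cM$; see \cite[(3.1)]{T1}. It acts on triples $(b,\phi,\zeta)$ consisting of an imaginary $1$-form, an imaginary function and a spinor. Here
$$\cL_0(b,\phi,\zeta)=(*db-d\phi,\ *d*b,\ D_A\zeta).$$
The bundle map $\cM$ sends $(b,\phi)$ to the spinor $\sqrt2\,(\cl(b)+\phi)\psi$, and acts on spinors by the adjoint.

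For any pair $(A,\psi)$, let $\gr(A,\psi)$ be the spectral flow from its operator $\cL+\epsilon$ to the corresponding operator for $(A_\nu,0)$, where $\epsilon>0$ is small. We use this to fix the $\Z$-grading of the Floer cohomology $\wh{HM}{}^*$ of Kronheimer and Mrowka \cite{KM}. A nondegenerate irreducible solution then has degree $\gr(A,\psi)$. A generator which comes from a reducible solution has degree at most $\gr(A,0)+\dim\ker\cL$.

\subsection{Max-min families}

By a theorem of Taubes \cite{T2}, $\wh{HM}{}^{-*}$ is isomorphic to the embedded contact homology $ECH_*(M,\xi,\Gamma)$. The latter is the homology of a complex generated by certain orbit sets in the class $\Gamma$. For a nonzero class $\sigma$, let $c_\sigma(\lambda)$ be the infimum of those $L$ for which $\sigma$ is represented by generators of action less than $L$. We use the following two results.

\begin{thm}[{\cite[Lemma 4.2]{Hu}}]\label{thm: mono}
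If $\lambda'\leq\lambda$ are nondegenerate, then $c_\sigma(\lambda')\leq c_\sigma(\lambda)$.
\end{thm}

\begin{thm}[{\cite[Lemma 2.5 and Proposition 2.6]{CHR}}]\label{thm: maxmin}
Let $\sigma\in\wh{HM}{}^k$ be nonzero. Suppose that for $r\geq r_0$ no generator of degree at least $k-2$ comes from a reducible solution. Then, for all $r>r_0$ outside a discrete set, there is an irreducible solution $(A_r,\psi_r)$ of degree $k$, such that:
\begin{enumerate}
\item $r\mapsto\cF(A_r,\psi_r)$ extends to a continuous, piecewise smooth function on $(r_0,\infty)$, with derivative $-\frac12\cE(A_r)$;
\item $\cE(A_r)\to2\pi c_\sigma(\lambda)$ as $r\to\infty$.
\end{enumerate}
\end{thm}

\section{The spectral flow estimate}\label{sec: sf}

\subsection{A priori bounds and statement of the estimate}

Let $(A,\psi)$ be any solution of \eqref{eq: SW} with $r\geq1$, possibly reducible or degenerate. Put $w=1-|\alpha|^2$. By \cite[Lemmas 2.2 and 2.3]{T1},
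\begin{equation}\label{eq: apriori}
w\geq-\frac Cr,\qquad|\beta|^2\leq\frac Cr\Big(|w|+\frac1r\Big),\qquad|\nabla_A^q\psi|\leq Cr^{q/2}\quad(q\leq13).
\end{equation}
Taubes obtains the first two bounds from the maximum principle, and the third from elliptic estimates on balls of radius comparable to $r^{-1/2}$. Only pointwise bounds on the geometry and on $\nu$ enter these arguments, so the constants depend only on $K$.

Substituting into \eqref{eq: SW} gives
\begin{equation}\label{eq: F}
|F_A|\leq C(1+r|w|),\qquad\Big|\cE(A)-r\int_M(w+|\beta|^2)\Big|\leq CV.
\end{equation}
We can therefore fix $C_1=C_1(K)$ so that the quantity $W=\cE(A)+C_1V$ satisfies
\begin{equation}\label{eq: W}
V+r\int_M|w|\ \leq\ W\ \leq\ CrV.
\end{equation}
Since $D_A\psi=0$ and $|\psi|\leq C$, the Weitzenböck formula yields
\begin{equation}\label{eq: grad}
\int_M|\nabla_A\psi|^2\leq C\int_M(1+|F_A|)\leq CW.
\end{equation}

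\begin{prop}\label{prop: sf}
Every solution of \eqref{eq: SW} with $r\geq1$ satisfies
$$\Big|\gr(A,\psi)+\frac{\cs(A)}{4\pi^2}\Big|+\dim\ker\cL\ \leq\ Cr^{23/24}\,W.$$
\end{prop}

What matters is that the right-hand side is linear in $W$ and that the exponent is less than one. The proof occupies the rest of this section.

\subsection{The scale function}

Set $\theta=r^{-4/11}$ and $m=(r\theta)^{1/2}$, so that $1\leq m\leq r^{1/2}$.

\begin{lemma}\label{lemma: scale}
There is a smooth function $u\geq cm$ on $M$ such that:
\begin{enumerate}
\item $|\nabla^qu|\leq Cu^{q+1}$ for $q\leq60$;
\item $|F_A|+|\nabla_A\psi|^2\leq Cu^2$, and $u\geq cr^{1/2}$ wherever $|\psi|^2\leq\frac12$;
\item $\int_Mu^3\leq Cr^{21/22}\log(r+1)\,W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be a function on a Euclidean ball of fixed radius, with $\|f\|_{C^{12}}\leq C$. Comparing $f$ with its Taylor polynomial on a concentric ball of radius $s$ gives $|f(0)|\leq C(s^{-3}\|f\|_{L^1}+s^{12})$. Optimizing in $s$, we find $\|f\|_{L^1}\geq c|f(0)|^{5/4}$.

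By \eqref{eq: apriori}, this applies to $w$ and to $|\nabla_A\psi|^2/r$ after rescaling the metric by $r$. Let
$$\Omega=\{|w|\geq\theta\}\cup\{|\nabla_A\psi|^2\geq r\theta\}.$$
For $x\in\Omega$, the integral of $r|w|+|\nabla_A\psi|^2$ over the ball $B(x,\frac12r^{-1/2})$ is then at least $c\,\theta^{5/4}r^{-1/2}$. Let $x_1,\dots,x_\ell$ be a maximal $r^{-1/2}$-separated subset of $\Omega$. By \eqref{eq: W} and \eqref{eq: grad},
$$\ell\leq C\theta^{-5/4}r^{1/2}W=Cr^{21/22}W.$$

The function $\rho=\min\big(m^{-1},\ r^{-1/2}+\operatorname{dist}(\cdot,\Omega)\big)$ is $1$-Lipschitz. Smoothing $1/\rho$ with a partition of unity subordinate to balls of radius $c\rho$ gives a function $u$ which is comparable to $1/\rho$ and satisfies (1).

On $\Omega$ we have $u\geq cr^{1/2}$, and (2) follows from \eqref{eq: apriori} and \eqref{eq: F}. Off $\Omega$ we have $|F_A|+|\nabla_A\psi|^2\leq Cm^2$. If moreover $|\psi|^2\leq\frac12$ at a point off $\Omega$, then $\theta>w\geq\frac12$, so $m\geq cr^{1/2}$. This proves (2).

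Finally, $m^3=r^{21/22}$ and
$$\int_Mu^3\leq Cm^3V+C\sum_i\int_{B(x_i,2)}\big(r^{-1/2}+\operatorname{dist}(\cdot,x_i)\big)^{-3}\leq Cm^3V+C\ell\log(r+1).$$
This proves (3).
\end{proof}

From now on we write $I=\int_Mu^3$.

\subsection{Turning off the spinor}

\begin{lemma}\label{lemma: count}
Let $\nabla$ be a metric connection on a bundle of real rank at most $8$, with curvature bounded by $Cu^2$. A space of sections on which $\int|\nabla x|^2\leq C\int u^2|x|^2$ has dimension at most $CI$.
\end{lemma}

\begin{proof}
For small $\delta>0$, cover $M$ by at most $C\delta^{-3}I$ balls $B(p,\delta/u(p))$, with multiplicity at most $C$. In the radial gauge on such a ball, the connection form is bounded by $C\delta u$. Suppose $x$ has mean zero on each ball in this gauge. The Poincaré inequality, summed over the balls, gives
$$\int u^2|x|^2\leq C\delta^2\int|\nabla x|^2+C\delta^4\int u^2|x|^2.$$
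If $x$ lies in the given space and $\delta=\delta(K)$ is small, this forces $x=0$. We have imposed at most $CI$ linear conditions.
\end{proof}

\begin{lemma}\label{lemma: mass}
$|\gr(A,\psi)-\gr(A,0)|+\dim\ker\cL\leq CI\log(r+1)$.
\end{lemma}

\begin{proof}
Consider $\cL_t=\cL_0+t\cM$ for $0\leq t\leq r^{1/2}$. Since $\cl(b)+\phi$ is $i$ times a quaternion, $\cM^2=2|\psi|^2$. With the convention $\cl(e_1)\cl(e_2)\cl(e_3)=1$, we also have
$$D_A\big((\cl(b)+\phi)\psi\big)=-\big(\cl(*db-d\phi)+*d*b\big)\psi+\sum_i\cl(e_i)(\cl(b)+\phi)\nabla_{e_i}\psi .$$
Hence $\cL_0\cM+\cM\cL_0$ is a bundle map of norm at most $C|\nabla_A\psi|$. Together with the Weitzenböck formula for $\cL_0$, this gives
$$\|\cL_tx\|^2\geq\int|\nabla x|^2+\big(2t^2|\psi|^2-Ct|\nabla_A\psi|-C|F_A|-C\big)|x|^2 .$$
By Lemma~\ref{lemma: scale}(2), we have $2t^2|\psi|^2\geq t^2-Cu^2$ and $Ct|\nabla_A\psi|\leq\frac12t^2+Cu^2$. Therefore
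$$\|\cL_tx\|^2\geq\int|\nabla x|^2+\big(\tfrac12t^2-Cu^2\big)|x|^2 .$$

Suppose $x$ is a combination of eigenvectors of $\cL_t$ with eigenvalues of absolute value at most $\frac12(t+m)$. Then $\int|\nabla x|^2\leq C\int u^2|x|^2$. By Lemma~\ref{lemma: count}, there are at most $CI$ such eigenvalues. This bounds the kernel. Since $|\cM|\leq C$, it also bounds by $CI$ the spectral flow over the interval $[t,t+c(t+m)]$. We can cover $[0,r^{1/2}]$ by $C\log(r+1)$ such intervals.
\end{proof}

\subsection{The eta invariant}

Let $D$ and $D'$ be the Dirac operators of two spin$^c$ connections which differ by $a$, and let $F$ and $F'$ be the curvatures of their determinant lines. Put $\bar\eta=\frac12(\eta+\dim\ker)$. By the Atiyah-Patodi-Singer theorem \cite{APS}, the complex spectral flow from $D'$ to $D$ is
\begin{equation}\label{eq: APS}
\bar\eta(D)-\bar\eta(D')\pm\frac1{16\pi^2}\int_Ma\wedge(F+F'),
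\end{equation}
where the sign is universal.

\begin{lemma}\label{lemma: eta}
Let $g'$ be a metric on $M$ with injectivity radius at least $c$, whose curvature and its first $50$ derivatives are bounded by $C$. If $|F|\leq C$, then $|\bar\eta(D)|\leq C\vol(g')$.
\end{lemma}

\begin{proof}
When the derivatives of $F$ are also bounded, this is the estimate of Cheeger-Gromov \cite{ChG} and Ramachandran \cite{Ra}. We recall the reason. In the formula
$$\eta(D)=\pi^{-1/2}\int_0^\infty t^{-1/2}\operatorname{Tr}(De^{-tD^2})\,dt,$$
the part $t\geq1$ is bounded by $\operatorname{Tr}e^{-D^2}\leq C\vol(g')$, and so is $\dim\ker D$. For $t\leq1$, the pointwise trace of $De^{-tD^2}$ is $O(t^{1/2})$ by \cite{BF}, uniformly in bounded geometry.

In general, let $D'$ be obtained by subtracting $a=\frac12\int_0^1d^*e^{-t\Delta}F\,dt$ from the connection. The standard heat kernel bounds give $|a|\leq C$. They also show that $F'=e^{-\Delta}F$ has bounded derivatives, so the first case applies to $D'$. The spectral flow from $D'$ to $D$ is at most the number of eigenvalues of $D'$ in $[-C,C]$, which is at most $C\vol(g')$. The integral in \eqref{eq: APS} obeys the same bound.
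\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: sf}]
By Lemma~\ref{lemma: scale}, the metric $g'$ obtained by multiplying the given one by $u^2$ satisfies the hypotheses of Lemma~\ref{lemma: eta} for the connection $A$. Its volume is $I$.

The invariant $\bar\eta(D_A)$ depends only on the conformal class of the metric \cite[Part II, Section 4]{APS}. Indeed, the dimension of the kernel is conformally invariant, and so is the Chern-Simons invariant of the metric, which governs the variation of $\bar\eta$. Hence $|\bar\eta(D_A)|\leq CI$. Lemma~\ref{lemma: eta}, applied to the original metric, also gives $|\bar\eta(D_{A_\nu})|\leq CV$.

Now apply \eqref{eq: APS} to $A_\nu$ and $A$. Here $F'=2i\,d(\mu-\mu_0)$ and $F=F'+2\,da$, so
$$\int a\wedge(F+F')=-2\cs(A)+4i\int(\mu-\mu_0)\wedge da .$$
The last term is at most $CW$ in absolute value. The integer $\gr(A,0)$ is a real spectral flow, to which only the Dirac operator contributes. Thus
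$$\Big|\gr(A,0)+\frac{\cs(A)}{4\pi^2}\Big|\leq C(I+W),$$
where the sign in front of $\cs$ is that of \cite[Proposition 2.2]{CHR}. We conclude by Lemmas~\ref{lemma: mass} and \ref{lemma: scale}(3), since $r^{21/22}\log^2(r+1)\leq Cr^{23/24}$.
\end{proof}

\section{The action bound}\label{sec: action}

\subsection{Nonzero classes of controlled degree}

The following lemma is a bound of Frøyshov type. Related bounds for hyperbolic manifolds, which also involve a spectral gap, were obtained by Lin and Lipnowski \cite{LL}.

\begin{lemma}\label{lemma: degree}
There is $C_2=C_2(K)$ such that $\wh{HM}{}^k\oplus\wh{HM}{}^{k-1}\neq0$ for all $k\leq-C_2V$.
\end{lemma}

\begin{proof}
By duality we may work with homology. Take $r=1$. By Proposition~\ref{prop: sf} and \eqref{eq: W}, every solution satisfies
\begin{equation}\label{eq: mono}
\Big|\gr+\frac{\cF}{2\pi^2}\Big|+\dim\ker\cL\leq CV.
\end{equation}
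The reducible solutions satisfy $|\cF|\leq CV$.

Choose a small admissible perturbation in the sense of \cite{KM}, and let $C^o,C^s,C^u$ be generated by the irreducible, boundary-stable and boundary-unstable critical points. By compactness, if the perturbation is small enough, each critical point lies over a configuration close to a solution of \eqref{eq: SW}. The perturbed functional there is within $1$ of the value of $\cF$ at that solution. The degree of an irreducible critical point is within $\dim\ker\cL$ of $\gr$, and the degree of a boundary-stable one is at least $\gr-\dim\ker\cL-2$. Two consequences follow from \eqref{eq: mono}.
\begin{enumerate}
\item $C^s$ vanishes in degrees below $-CV$.
\item The map $\partial^u_o:C^u\to C^o$ vanishes in degrees below $-CV$. Indeed, the functional decreases along trajectories. An irreducible critical point which is reached from a reducible one therefore has $\cF\leq CV$, and hence has degree at least $-CV$.
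\end{enumerate}

Recall from \cite[Section 22]{KM} the complexes $\wh C=C^o\oplus C^u$ and $\overline C=C^s\oplus C^u$, and the chain map $p:\wh C\to\overline C$. By (1), in degrees below $-CV$ every cycle $x$ of $\overline C$ lies in $C^u$. By (1) and (2), $(0,x)$ is then a cycle of $\wh C$, and $p(0,x)=x$. Hence $\wh{HM}_*\to\overline{HM}_*$ is onto in these degrees. Since the spin$^c$ structure is torsion, $\overline{HM}_*$ is nonzero and $2$-periodic \cite[Section 35.1]{KM}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: action}}\mbox{}

\step{Step 1.} Let $\lambda$ be as in Section~\ref{sec: SW}. By Lemma~\ref{lemma: degree}, there are two nonzero classes of distinct degrees in the interval $[-CV,0]$. Let $\sigma$ be either one, and let $k$ be its degree. We claim that $c_\sigma(\lambda)\leq CV$.

By Proposition~\ref{prop: sf} and \eqref{eq: W}, a generator which comes from a reducible solution has degree at most
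$$-\frac{r^2V}{8\pi^2}+Cr^{47/24}V.$$
This is less than $k-2$ for all $r\geq r_0$, where $r_0$ depends only on $K$. Hence Theorem~\ref{thm: maxmin} applies. The solutions $(A_r,\psi_r)$ have degree $k$, and $|k|\leq CV\leq CW$. Proposition~\ref{prop: sf} thus gives
$$|\cs(A_r)|\leq Cr^{23/24}W(r),\qquad\text{where } W(r)=\cE(A_r)+C_1V .$$
Increase $r_0$ so that $|\cs(A_r)|\leq\frac12rW(r)$ for $r>r_0$. Consider the continuous, piecewise smooth function
$$y(r)=-\frac2r\cF(A_r,\psi_r)+C_1V=W(r)-\frac{\cs(A_r)}r .$$
It satisfies $\frac12W\leq y\leq\frac32W$. By Theorem~\ref{thm: maxmin}(1),
$$y'(r)=\frac{\cs(A_r)}{r^2}\leq Cr^{-25/24}\,y(r).$$
We have $y(r_0+1)\leq CV$ by \eqref{eq: W}, and $r^{-25/24}$ is integrable at infinity. Hence $y(r)\leq CV$ for all larger $r$. It follows that $\cE(A_r)\leq CV$, and Theorem~\ref{thm: maxmin}(2) proves the claim.

\step{Step 2.} Let $\lambda\leq\lambda_0$ be as in the theorem. After a small perturbation which increases $\lambda_0$, we may assume that $\lambda_0$ is nondegenerate and $(K+1)$-bounded with $J$ generic, and that $\lambda<\lambda_0$ everywhere.

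Suppose first that $\lambda$ is nondegenerate. By Step 1 and Theorem~\ref{thm: mono}, both of our classes are represented by orbit sets of $\lambda$ of action at most $C\vol(\lambda_0)$. The empty set can occur in only one of the two degrees, so one of these orbit sets is nonempty.

In general, approximate $\lambda$ in the $C^\infty$-topology by nondegenerate forms. Their periods are bounded from below, so the orbit sets just found consist of a bounded number of orbits of bounded period. A subsequence converges to a nonempty orbit set of $\lambda$ in the class $\Gamma$, with the same bound on the action. \qed

\section{Construction of the branched covers}\label{sec: covers}

\subsection{Main proposition}

Suppose $\|M\|>0$, and put $v=v_3\|M\|/6\pi$. The group $\pi=\pi_1(M)$ is residually finite, by \cite{He} and geometrization. Fix a decreasing sequence of normal subgroups $\pi_n$ of finite index $d_n$, with trivial intersection. Let $M_n$ be the corresponding covers.

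Given a graph $G\subset M$, fix a regular neighborhood made of $0$-handles and $1$-handles. Inside it, fix an oriented thickening of $G$ made of one disk for each vertex and one band for each edge. Let $P$ be a subgraph of the preimage of $G$ in $M_n$, and let $t$ assign $0$ or $1$ to each edge of $P$. We use the following notation.
\begin{itemize}
\item $\cU(P)$ is the union of the lifted handles along $P$.
\item $F(P,t)\subset\cU(P)$ is the union of the lifted disks and bands, where the band along $e$ is given $t_e$ extra full twists.
\item $\wh M(P,t)$ is obtained from two copies of $M_n$, cut open along $F(P,t)$, by gluing them crosswise. It is a double cover of $M_n$, branched along $\partial F(P,t)$.
\end{itemize}

\begin{prop}\label{prop: torsion}
There is a graph $G\subset M$, and for each $n$ a pair $(P_n,t_n)$, such that $P_n$ has $o(d_n)$ vertices and edges, $\wh M_n=\wh M(P_n,t_n)$ is connected, and
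$$\log|\Tor H_1(\wh M_n)|\geq vd_n-o(d_n).$$
\end{prop}

Until Section~\ref{sub: end} we assume that $M$ is irreducible. Choose a Heegaard splitting of genus $g$, whose spines $G_1$ and $G_2$ are wedges of circles. It gives a cell structure on $M$ with $1$-skeleton $G_1$, whose $2$-cells are dual to the edges of $G_2$. Let $G$ be the union of $G_1$, $G_2$, and an edge joining their vertices.

The preimages $G_1^n,G_2^n\subset M_n$ are Cayley graphs of $\pi/\pi_n$. The cellular boundary map of $M_n$ in degree two is a matrix $\partial_n$, with rows indexed by the edges of $G_1^n$ and columns by the edges of $G_2^n$. Given spanning trees $T_i\subset G_i^n$, let $\partial_n'$ be the submatrix indexed by the edges outside the trees. It is square of size $(g-1)d_n+1$.

\subsection{A large minor}

\begin{lemma}\label{lemma: minor}
There are integers $j_n=o(d_n)$ with the following property. For any spanning trees $T_1$ and $T_2$, one can delete $j_n$ rows and $j_n$ columns from $\partial'_n$ so that the remaining determinant has absolute value at least $\exp(vd_n-o(d_n))$. The error term does not depend on the trees.
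\end{lemma}

\begin{proof}
Take the boundary map of $\wt M$ in degree two, which is a $g\times g$ matrix over $\Z\pi$. Delete one row and one column, corresponding to edges of $G_1$ and $G_2$ of infinite order in $\pi$, and call the result $\Phi$. By \cite[Theorems 4.3 and 4.9]{Lu}, which rest on \cite{LS}, the operator $\Phi$ is injective on $\ell^2(\pi)^{g-1}$ and has Fuglede-Kadison determinant $e^v$. In other words, the spectral measure $\tau$ of $(\Phi^*\Phi)^{1/2}$ has no atom at $0$, and $\int\log s\,d\tau(s)=v$.

Let $\Phi_n$ be the corresponding submatrix of $\partial_n$. Its norm is bounded. For each $q$, the number $d_n^{-1}\operatorname{tr}(\Phi_n^*\Phi_n)^q$ is eventually equal to $\int s^{2q}d\tau$. Hence the counting measure of the singular values of $\Phi_n$, divided by $d_n$, converges weakly to $\tau$.

Let $\delta<1$ be a positive number which is not an atom of $\tau$. The number of singular values below $\delta$ is $(\tau[0,\delta]+o(1))d_n$, and the product of the others is at least $\exp(vd_n-o(d_n))$. Letting $\delta\to0$ slowly, we find $k_n=(g-1)d_n-o(d_n)$ such that the product of the $k_n$ largest singular values is at least $\exp(vd_n-o(d_n))$.

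The sum of the squares of the $k_n\times k_n$ minors of $\Phi_n$ is the $k_n$th elementary symmetric function of the squared singular values. There are $e^{o(d_n)}$ such minors. Hence one of them has absolute value at least $\exp(vd_n-o(d_n))$.

Now, the columns of $\partial_n$ are cycles of $G_1^n$ and its rows are cycles of $G_2^n$. Therefore $\partial_n=R_1\partial_n'R_2^{\,t}$, where the columns of $R_i$ are the fundamental cycles of $T_i$. The matrices $R_i$ are totally unimodular. By the Cauchy-Binet formula, our minor is a combination of the $k_n\times k_n$ minors of $\partial_n'$, with coefficients in $\{0,\pm1\}$. There are again $e^{o(d_n)}$ of these, so one of them is as large as required. Set $j_n=(g-1)d_n+1-k_n$.
\end{proof}

\subsection{Construction of the graph}

We next choose the trees. Fix a lift $e_0$ of the edge which joins $G_1$ to $G_2$. Let $R_n\to\infty$ so slowly that $R_nj_n=o(d_n)$ and that the balls of radius $R_n$ in $G_i^n$ have as many vertices as in the Cayley graphs of $\pi$.

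In $G_i^n$, take a maximal set of vertices at mutual distances greater than $2R_n$, containing the endpoint of $e_0$. The group $\pi$ has exponential growth, so this set has $o(d_n/R_n)$ elements. Joining nearby elements by paths of length at most $4R_n+1$, we find a tree $B_i$ which contains the set and has $o(d_n)$ edges. Extend $B_i$ to a spanning tree $T_i$ in which every vertex is within distance $2R_n$ of $B_i$.

Let $J_1$ and $J_2$ be the sets of edges deleted in Lemma~\ref{lemma: minor}, and let $\Delta$ be the absolute value of the remaining determinant. Let $P^i$ be the union of $B_i$, $J_i$, and the paths in $T_i$ from the endpoints of $J_i$ to $B_i$. Then
$$P=P^1\cup e_0\cup P^2$$
is connected and has $o(d_n)$ edges. The fundamental cycles $z_e$, for $e\in J=J_1\cup J_2$, form a basis of $H_1(P)$. Write $b=|J|=2j_n$.

The graph $T_2\cup J_2$ collapses onto $P^2$. Its complement retracts onto the union of $G_1^n$ and the $2$-cells dual to the edges outside $T_2\cup J_2$. It follows that
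\begin{equation}\label{eq: delta}
\big|H_1(M_n-P^2)/\langle z_e:e\in J_1\rangle\big|=\Delta .
\end{equation}

\subsection{Twisting the bands}

\begin{lemma}\label{lemma: twist}
For some $t$, supported on $J$, we have $|\Tor H_1(\wh M(P,t))|\geq8^{-b}\Delta$.
\end{lemma}

\begin{proof}
Let $X$ be the complement of the interior of $\cU(P)$, and let $\Sigma=\partial X$, a surface of genus $b$. We identify $X$ with $M_n$ cut open along $F(P,t)$, so that $\Sigma$ is the double of $F(P,t)$. For $e\in J$, let $m_e\in H_1(\Sigma)$ be the meridian of $e$. Let $x_e^\pm(t)$ be the push-offs of $z_e$ to the two sides of $F(P,t)$. With suitable orientations, $x_e^\pm(t)=x_e^\pm(0)+t_em_e$.

Put $l_e=\frac12(x_e^+(0)+x_e^-(0))$. The two halves of $\Sigma$ carry opposite orientations, so the $l_e$ have zero mutual intersection numbers. Hence $(m_e,l_e)_{e\in J}$ is a symplectic basis of $H_1(\Sigma;\R)$. We declare it to be orthonormal.

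\step{Step 1.} Since $\chi(X)=1-b$, the group $H_1(X)$ has a presentation with $b$ more generators than relations. Given $y_1,\dots,y_b\in H_1(\Sigma;\R)$, adjoin them to the relations, and let $\omega(y_1,\dots,y_b)$ be the determinant of the resulting square matrix. For integral classes, $|\omega|$ is the order of $H_1(X)/\langle y_1,\dots,y_b\rangle$, or $0$ if this group is infinite.

The alternating form $\omega$ vanishes if one of its arguments lies in the Lagrangian subspace $\Lambda=\ker(H_1(\Sigma;\R)\to H_1(X;\R))$. If $w_1,\dots,w_b$ is an orthonormal basis of $\Lambda$, it follows that
$$\omega(y_1,\dots,y_b)=\kappa\det(y_i\cdot w_j)$$
for some $\kappa\in\R$, where the dot is the intersection pairing. In particular, $|\omega|\leq|\kappa|$ on orthonormal tuples.

Killing the $m_e$ for $e\in J_1$ turns $H_1(X)$ into $H_1(M_n-P^2)$. Moreover, for $e\in J_1$ the class $x_e^+(0)-l_e$ is a combination of these same meridians, because $P^1$ and $P^2$ are disjoint. By \eqref{eq: delta},
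$$\Delta=\big|\omega\big((m_e,l_e)_{e\in J_1}\big)\big|\leq|\kappa|.$$

\step{Step 2.} The polynomial $p(t)=\omega\big((l_e+t_em_e)_{e\in J}\big)$ is affine in each variable. Since $(w_j)$ is an orthonormal basis of a Lagrangian subspace, the matrix $(l_e\cdot w_j+i\,m_e\cdot w_j)$ is unitary. Hence $|p(i,\dots,i)|=|\kappa|$. Interpolating between $0$ and $1$ in each variable gives
$$|\kappa|\leq(1+\sqrt2)^b\max_{t\in\{0,1\}^J}|p(t)|.$$
Choose $t$ realizing the maximum, and write $x_e^\pm=x_e^\pm(t)$. The group
$$H=H_1(X)/\langle x_e^++x_e^-:e\in J\rangle$$
is then finite, of order $2^b|p(t)|\geq2^{-b}\Delta$.

\step{Step 3.} Let $\iota$ be the involution of $\Sigma$ which exchanges the two halves. It satisfies $\iota x_e^\pm=x_e^\mp$ and $\iota m_e=-m_e$. By the Mayer-Vietoris sequence, $H_1(\wh M(P,t))$ is the quotient of $H_1(X)\oplus H_1(X)$ by the elements $(y,-\iota y)$ with $y\in H_1(\Sigma)$.

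The formulas $y\mapsto(y,-y)$ and $(y,y')\mapsto y-y'$ therefore define homomorphisms
$$H\to H_1(\wh M(P,t))\to H,$$
whose composition is multiplication by $2$. An element of the kernel of the first map has order at most two and lies in the image of $H_1(\Sigma)$. That image is generated by $2b$ elements, so the kernel has order at most $4^b$. The image of $H$ is thus a finite subgroup of order at least $8^{-b}\Delta$.
\end{proof}

\subsection{Completion of the proof of Proposition~\ref{prop: torsion}}\label{sub: end}

If $M$ is irreducible, the proposition follows from Lemmas~\ref{lemma: minor} and \ref{lemma: twist}, since $b=o(d_n)$.

In general, $\|M\|$ is the sum of the simplicial volumes of the prime summands. In each summand of positive simplicial volume, choose a graph as above which avoids the balls used to form the connected sum. The preimage in $M_n$ of the punctured summand consists of isomorphic regular covers, of total degree $d_n$. Carry out the construction in each of them, and let $P_n$ be the union of the resulting graphs. The manifold $\wh M_n$ is connected, and each of the branched covers just constructed is a connected summand of it. The orders of the torsion subgroups multiply under connected sum. \qed

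\section{Construction of the contact forms}\label{sec: forms}

Let $\lambda=f\lambda_0\leq\lambda_0$ be as in Theorem~\ref{thm: main}, with $\|M\|>0$. Fix $J$ so that $(\lambda_0,J)$ has charts of size $K$. Let $\cN_n\subset\wh M_n$ be the preimage of $\cU(P_n)$. In the last two sections, constants may depend on all the choices made in $M$, but never on $n$.

\begin{prop}\label{prop: forms}
There are contact forms $\lambda_n\leq\lambda_n^\sharp$ and metrics $g_n$ on $\wh M_n$ such that:
\begin{enumerate}
\item Outside $\cN_n$, $\lambda_n$ is pulled back from $\lambda$, and $g_n$ is pulled back from the metric of $(\lambda_0,J)$.
\item The metrics $g_n$ have uniformly bounded geometry, and the Reeb vector fields of the $\lambda_n$ have uniformly bounded length. For each fixed $R$, the $R$-neighborhood of $\cN_n$ has volume $o(d_n)$.
\item $\lambda_n^\sharp$ is $(K+1)$-bounded, and $\vol(\lambda_n^\sharp)\leq2d_n\vol(\lambda_0)+o(d_n)$.
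\end{enumerate}
\end{prop}

\begin{proof}
The construction is the usual one for covers branched along transverse links \cite{Go}. We carry it out using finitely many local models.

\step{Step 1.} (The branch locus.) Let $L_n=\partial F(P_n,t_n)$. In each handle of $\cU(P_n)$, this link is the lift of one of finitely many tangles in $M$. There are two tangles for each $1$-handle, and one for each $0$-handle and each set of incident half-edges. The tangles meet at lifts of finitely many junction points.

Isotope the tangles to be positively transverse to $\xi$, first near the junction points, and then inside each handle by a $C^0$-small isotopy relative to the ends. Near each junction point, choose cylindrical coordinates about the link in which $\xi=\ker(dz+\rho^2d\vartheta)$. By the relative neighborhood theorem for transverse arcs, these coordinates extend along each arc, up to a translation in $z$.

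All of this is done once and for all in $M$. Hence there is $\varepsilon>0$, independent of $n$, such that $L_n$ has a tubular neighborhood $\{\rho\leq3\varepsilon\}\subset\cU(P_n)$ on which $\lambda_0=e^{h}(dz+\rho^2d\vartheta)$ for some function $h$.

\step{Step 2.} (The forms $\lambda_n$.) Let $\chi(\rho)$ be a cutoff function which equals $1$ for $\rho\leq\varepsilon$ and $0$ for $\rho\geq2\varepsilon$. In the branched cover, use coordinates $(z,\rho,\vartheta')$ with $\vartheta=2\vartheta'$. The pullback $\lambda_n^\flat$ of $e^{-\chi h}\lambda_0$ equals $dz+2\rho^2d\vartheta'$ near the branch locus, so it is a smooth contact form on $\wh M_n$. Set $\lambda_n=f^{1-\chi}\lambda_n^\flat$. Then $\lambda_n\leq\lambda_n^\flat$.

Let $J_n$ be the pullback of $J$ outside $\{\rho\leq\varepsilon\}$ and the standard complex structure on $\{\rho\leq\varepsilon/2\}$. In between, interpolate along geodesics in the hyperbolic plane of compatible complex structures. Let $g_n$ be the metric of $(\lambda_n^\flat,J_n)$.

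These objects are assembled from finitely many local models, and $P_n$ has $o(d_n)$ cells. This proves (1) and (2). It also shows that $(\lambda_n^\flat,J_n)$ has charts of some size $K'$ which is independent of $n$.

\step{Step 3.} (The forms $\lambda_n^\sharp$.) The number $K'$ depends on our choices. We remove this dependence by rescaling near $\cN_n$.

Call a point of $\wh M_n$ {\em regular} if the chart of size $K$ at its image in $M_n$ misses $\cU(P_n)$. That chart then lifts to a chart of size $K$ for $(\lambda_n^\flat,J_n)$. The charts of size $K'$ at the other points lie within some distance $R_0$ of $\cN_n$.

Let $U=U(K')$ be given by Lemma~\ref{lemma: rescale}(2). Choose a function $\varphi_n:\wh M_n\to[0,\log U]$ which equals $\log U$ on the $R_0$-neighborhood of $\cN_n$ and vanishes outside the $R_1$-neighborhood. If $R_1$ is large, independently of $n$, we can take $\varphi_n$ to be a slowly varying function of a smoothed distance to $\cN_n$. It then satisfies the hypothesis of Lemma~\ref{lemma: rescale}(1) at all regular points.

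By the two parts of that lemma, $\lambda_n^\sharp=e^{\varphi_n}\lambda_n^\flat$ is $(K+1)$-bounded. It agrees with the pullback of $\lambda_0$ outside a set whose volume is $o(d_n)$. This proves (3).
\end{proof}

\section{Exponential growth of homology classes}\label{sec: count}

\subsection{Counting the classes of orbit sets}

For $A>0$, let $\mathcal C_n(A)\subset H_1(\wh M_n)$ be the set of classes represented by orbit sets of $\lambda_n$ of action at most $Ad_n$.

\begin{prop}\label{prop: count}
$\displaystyle\limsup_{n\to\infty}\frac1{d_n}\log|\mathcal C_n(A)|\leq2A\,h_\pi(\lambda)$.
\end{prop}

\begin{proof}
Fix $\varepsilon>0$ much smaller than the injectivity radii of the $g_n$. Consider the graph in $\wh M_n$ whose vertices form a maximal $\varepsilon$-separated set and whose edges are the geodesics of length at most $3\varepsilon$ between vertices. It has bounded valence and at most $Cd_n$ vertices. Assign to each point a nearest vertex.

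Fix $T\geq1$. The constants $C$ below are independent of both $T$ and $n$. Take an orbit set of action at most $Ad_n$. Cut each orbit of period at least $T$ into segments of duration in $[T,2T)$, which we call {\em long pieces}. Call each orbit of period less than $T$ a {\em short piece}. There are at most $s=\lfloor Ad_n/T\rfloor$ long pieces.

Approximate each piece by an edge path between the vertices assigned to its endpoints, using at most $C$ edges per unit of time. (An orbit of length at most $\varepsilon$ is replaced by a constant path.) The sum of these paths is a cycle which is homologous to the orbit set.

Choose $R=R(T)$ so large that the following holds. Every loop in $\wt M$ which is at most twice as long as one of these pieces or paths is contractible in the ball of radius $R$ about its base point. Call a piece {\em good} if its initial vertex is at distance greater than $2R$ from $\cN_n$, and {\em bad} otherwise. For large $n$, the ball of radius $R$ about the initial vertex of a good piece is a copy of a ball in $\wt M$, together with its flow. This is because the $\pi_n$ have trivial intersection, and the double cover is trivial away from $\cU(P_n)$.

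\step{Bad pieces.} Their paths lie within a fixed distance of $\cN_n$. By Proposition~\ref{prop: forms}(2), their sum is an integral chain supported on a fixed set of $o(d_n)$ edges. The absolute values of its coefficients add up to at most $CAd_n$. There are $e^{o(d_n)}$ such chains.

\step{Good short pieces.} These are contractible, by the choice of $R$, and can be discarded.

\step{Good long pieces.} By the choice of $R$, the path of such a piece is determined up to homotopy by its two end vertices. Once the initial vertex is given, there are at most $CN(2T)$ possibilities for the terminal one, by the definition of $N$. Hence the pair of end vertices belongs to a fixed set with at most $Y=Cd_nN(2T)$ elements.

\vskip.1in
The homology class of the orbit set is determined by the bad chain, together with a multiset of at most $s$ pairs. Therefore
$$|\mathcal C_n(A)|\leq e^{o(d_n)}\binom{Y+s}{s}\leq e^{o(d_n)}\big(e(1+Y/s)\big)^s .$$
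It follows that
$$\limsup_{n\to\infty}\frac1{d_n}\log|\mathcal C_n(A)|\leq\frac AT\Big(1+\log\big(1+CTN(2T)/A\big)\Big).$$
Now let $T\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: main}}

We may assume that $\|M\|>0$. Set $A=3C_{K+1}\vol(\lambda_0)$, where $C_{K+1}$ is the constant of Theorem~\ref{thm: action}. Apply that theorem to the forms $\lambda_n\leq\lambda_n^\sharp$ of Proposition~\ref{prop: forms}. For large $n$, it shows that every admissible class of $\wh M_n$ belongs to $\mathcal C_n(A)$. There are $|\Tor H_1(\wh M_n)|$ admissible classes. By Propositions~\ref{prop: torsion} and \ref{prop: count},
$$\frac{v_3\|M\|}{6\pi}\leq2A\,h_\pi(\lambda).$$
Together with Lemma~\ref{lemma: bowen}, this proves the theorem with $c_K=v_3/(36\pi C_{K+1})$. \qed

\begin{thebibliography}{ADMP}

\bibitem[AASS]{AASS} A. Abbondandolo, M. Alves, M. Sa\u{g}lam and F. Schlenk, {\em Entropy collapse versus entropy rigidity for Reeb and Finsler flows}, arXiv:2103.01144.

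\bibitem[Al]{Al} M. Alves, {\em Cylindrical contact homology and topological entropy}, Geom. Topol. 20 (2016).

\bibitem[ACH]{ACH} M. Alves, V. Colin and K. Honda, {\em Topological entropy for Reeb vector fields in dimension three via open book decompositions}, arXiv:1705.08134.

\bibitem[ADMP]{ADMP} M. Alves, L. Dahinden, M. Meiwes and A. Pirnapasov, {\em $C^0$-stability of topological entropy for Reeb flows in dimension 3}, arXiv:2311.12001.

\bibitem[AM]{AM} M. Alves and M. Meiwes, {\em Polytopes and $C^0$-Riemannian metrics with positive $h_{\rm top}$}, arXiv:2602.08521.

\bibitem[AMS]{AMS} M. Alves, M. Meiwes and B. Sohn, {\em Robustness of topological entropy under small area deformations}, arXiv:2608.31132.

\bibitem[APS]{APS} M. Atiyah, V. Patodi and I. Singer, {\em Spectral asymmetry and Riemannian geometry I--III}, Math. Proc. Cambridge Philos. Soc. 77--79 (1975--76).

\bibitem[BV]{BV} N. Bergeron and A. Venkatesh, {\em The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).

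\bibitem[BF]{BF} J.-M. Bismut and D. Freed, {\em The analysis of elliptic families II}, Comm. Math. Phys. 107 (1986).

\bibitem[Bo]{Bo} R. Bowen, {\em Entropy and the fundamental group}, Lecture Notes in Math. 668, Springer, 1978.

\bibitem[BD]{BD} J. Brock and N. Dunfield, {\em Injectivity radii of hyperbolic integer homology 3-spheres}, Geom. Topol. 19 (2015).

\bibitem[ChG]{ChG} J. Cheeger and M. Gromov, {\em Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss-Bonnet theorem for open manifolds}, J. Differential Geom. 21 (1985).

\bibitem[CDR]{CDR} V. Colin, P. Dehornoy and A. Rechtman, {\em On the existence of supporting broken book decompositions for contact forms in dimension 3}, Invent. Math. 231 (2023).

\bibitem[CH]{CH} V. Colin and K. Honda, {\em Reeb vector fields and open book decompositions}, arXiv:0809.5088.

\bibitem[CHR]{CHR} D. Cristofaro-Gardiner, M. Hutchings and V. Ramos, {\em The asymptotics of ECH capacities}, Invent. Math. 199 (2015); arXiv:1210.2167.

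\bibitem[CS]{CS} D. Cristofaro-Gardiner and N. Savale, {\em Sub-leading asymptotics of ECH capacities}, arXiv:1811.00485.

\bibitem[GHS]{GHS} H. Geiges, J. Hedicke and M. Sa\u{g}lam, {\em Bott-integrable Reeb flows on 3-manifolds}, arXiv:2302.07701.

\bibitem[Go]{Go} J. Gonzalo, {\em Branched covers and contact structures}, Proc. Amer. Math. Soc. 101 (1987).

\bibitem[Gr]{Gr} M. Gromov, {\em Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem[Ha]{Ha} B. Hayes, {\em Fuglede-Kadison determinants and sofic entropy}, Geom. Funct. Anal. 26 (2016).

\bibitem[He]{He} J. Hempel, {\em Residual finiteness for 3-manifolds}, Ann. of Math. Stud. 111, Princeton Univ. Press, 1987.

\bibitem[Hu]{Hu} M. Hutchings, {\em Quantitative embedded contact homology}, J. Differential Geom. 88 (2011).

\bibitem[KMc]{KMc} S. Kojima and G. McShane, {\em Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. 22 (2018).

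\bibitem[KM]{KM} P. Kronheimer and T. Mrowka, {\em Monopoles and three-manifolds}, Cambridge Univ. Press, 2007.

\bibitem[Le]{Le} T. L\^e, {\em Growth of homology torsion in finite coverings and hyperbolic volume}, Ann. Inst. Fourier 68 (2018).

\bibitem[LL]{LL} F. Lin and M. Lipnowski, {\em Closed geodesics and Fr{\o}yshov invariants of hyperbolic three-manifolds}, preprint, 2021.

\bibitem[Lu]{Lu} W. L\"uck, {\em $L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[LS]{LS} W. L\"uck and T. Schick, {\em $L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. 9 (1999).

\bibitem[MS]{MS} L. Macarini and F. Schlenk, {\em Positive topological entropy of Reeb flows on spherizations}, Math. Proc. Cambridge Philos. Soc. 151 (2011).

\bibitem[Ra]{Ra} M. Ramachandran, {\em von Neumann index theorems for manifolds with boundary}, J. Differential Geom. 38 (1993).

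\bibitem[T1]{T1} C. Taubes, {\em The Seiberg-Witten equations and the Weinstein conjecture}, Geom. Topol. 11 (2007); arXiv:math/0611007.

\bibitem[T2]{T2} C. Taubes, {\em Embedded contact homology and Seiberg-Witten Floer cohomology I}, Geom. Topol. 14 (2010).

\end{thebibliography}

\end{document}
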